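\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{The scaling limit of two-sided level sets of the 2D discrete Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of two-sided level-set percolation for the discrete Gaussian free field on the square lattice. For all $a,b$ larger than an absolute constant, the set of sites joined to the boundary by a path on which the field stays in $[-a,b]$ converges, jointly with the field, to the two-valued local set $\A_{-a-\kappa,b+\kappa}$ of the continuum field. The correction $\kappa$ is bounded and depends only on $a+b$. The model thus has a whole phase of conformally invariant limits, whose dimension depends on the width of the interval. The main step is a height gap theorem for a percolation model that is neither self-dual nor monotone in the field.
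\end{abstract}
\maketitle

\section{Introduction}

The two-dimensional continuum Gaussian free field (GFF) has no pointwise values, but it does have level sets. Schramm and Sheffield \cite{SS1,SS2} constructed its level lines, which are SLE$_4$ curves, and obtained them as limits of level lines of the discrete field. Aru, Sep\'ulveda and Werner \cite{ASW} then introduced the two-valued sets $\A_{-a,b}$. Aru, Lupu and Sep\'ulveda \cite{ALS1} extended their theory and introduced the one-sided analogues, the first passage sets.

These sets are defined through the Markov property, but the picture behind them is one of percolation: $\A_{-a,b}$ should be what one reaches from the boundary while keeping the field between $-a$ and $b$. For first passage sets this picture was justified on the metric graph in \cite{ALS2}. The two-sided question is of a different nature. In the continuum, a two-valued set is the intersection of two first passage sets \cite{ALS1}. A lattice field can jump over the interval $[-a,b]$, so high and low sites can combine into a single obstacle, and no such identity holds.

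Even the existence of long two-sided paths was settled only recently. Aru, Garban and Sep\'ulveda \cite{AGS} showed that there are none for vector-valued fields, and pointed to a different behaviour in the scalar case. Gao and Zhang \cite{GZ} proved that such paths, if present, have superlinear length. Gao, Nolin and Qian \cite{GNQ} found crossings at scale $N$ for intervals of width of order $\sqrt{\log\log N}$. Fang and Xu \cite{FX} showed that a large fixed width suffices. These works do not identify a scaling limit.

In this article we identify the limit for all sufficiently large $a$ and $b$. It is a two-valued set, with levels shifted by a lattice constant.

\subsection{Overview of results}

Let $D$ be a Jordan domain. Let $\Lambda_\eps\subset\eps\Z^2$ be finite sets whose complements are connected and converge to $\C\setminus D$ in the Hausdorff distance. The discrete GFF $\phi_\eps$ vanishes outside $\Lambda_\eps$ and has density proportional to $\exp(-\frac12\sum_{\{x,y\}}(\phi_x-\phi_y)^2)$, the sum being over edges. It converges to the zero boundary GFF $\Phi$ in $D$, normalized as in \cite{ALS1}, so that $\lambda=\sqrt{\pi/8}$.

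Let $K_\eps$ be the nearest-neighbour component of $\{-a\le\phi_\eps\le b\}$ that contains the complement of $\Lambda_\eps$.

\begin{thm}\label{main}
There are a constant $a_0$ and a bounded function $\kappa:[2a_0,\infty)\to\mathbb R$ such that, for all $a,b\ge a_0$ and all $D$ and $\Lambda_\eps$ as above,
\[
(\phi_\eps,K_\eps)\longrightarrow\big(\Phi,\ \A_{-a-\kappa,\,b+\kappa}(\Phi)\cup(\C\setminus D)\big),\qquad \kappa=\kappa(a+b),
\]
in law as $\eps\to0$. The fields converge as distributions and the sets in the Hausdorff distance.

Jointly, the harmonic extension of the values of $\phi_\eps$ on $K_\eps$ and its neighbours converges, locally uniformly in each component of the complement of the limit, to the label $-a-\kappa$ or $b+\kappa$ of that component.
\end{thm}

The limit is conformally invariant and is a measurable function of $\Phi$. By \cite{SSV}, its part inside $D$ has Hausdorff dimension
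\[
2-\frac{2\lambda^2}{(a+b+2\kappa(a+b))^2}.
\]
Thus no tuning of the levels is needed to see a non-trivial conformally invariant limit, and its exponents depend on the levels.

\begin{rem}
Some lower bound on the width is necessary. If $a+b<1/3$, the level set inside $\Lambda_\eps$ is dominated by subcritical Bernoulli percolation and $K_\eps$ collapses to the boundary. We do not locate the transition, and we do not compute $\kappa$.
\end{rem}

Let us describe the proof. Every subsequential limit of $K_\eps$ is a thin local set, so the task is to find its harmonic function. A Peierls argument on Whitney squares shows that this function has a constant sign in each hole. The harder point is that, once the field is centred at the middle of the interval, the modulus of its boundary values is deterministic.

For this we run a random walk until it is close to the cluster. Next to it we find a small separate cluster, the \emph{island}, whose law is comparable to a fixed one. We join the island to the main cluster by a thin path, in such a way that almost nothing else becomes attached. The harmonic function is a martingale along the walk, so at most scales it is nearly constant. The cluster and the island must therefore have had the same boundary value. As they were essentially independent, this value is a constant.

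The study of boundary values under the harmonic measure originates in the height gap lemma of \cite{SS1}, extended to convex gradient fields in \cite{Mil}. Those proofs treat the interface between the two signs, by a coupling argument that we do not use. Local modifications of the field were used to prove a uniqueness statement in \cite{GM}. Our pivotal estimate follows the decision tree argument of \cite{OS} and of Garban's appendix to \cite{SSm}. The crossing theorem of \cite{FX} is an essential input.

\subsection{Outline of the paper}

Section \ref{s.pre} collects preliminaries and states the results that we import. Section \ref{s.harm} studies the harmonic function of the cluster. In Section \ref{s.piv} we show that few places are pivotal. Section \ref{s.gap} contains the height gap theorem, and in Section \ref{s.lim} we identify the limit.

\section{Preliminaries}\label{s.pre}

Until Section \ref{s.lim} we work on $\Z^2$, with a zero boundary GFF $\phi$ in a finite set $\Lambda$ whose complement is connected. By symmetry we assume $a\ge b$, and put
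\[
w=\frac{a+b}2,\qquad u=\frac{a-b}2,\qquad\psi=\phi+u .
\]
A site is \emph{open} if $|\psi|\le w$ there, and \emph{closed} otherwise. Let $K$ be the open cluster containing $\Lambda^c$. Paths and circuits are nearest-neighbour ones, except that $*$-paths may also take diagonal steps. We write $\hat A$ for the union of a set $A$ and its neighbours.

Discs $B=B(x,R)$ are identified with the sites they contain, and $sB=B(x,sR)$. Their radii are tacitly larger than a fixed constant. The constants $c,C$ may depend on $w$, but not on $u$, $\Lambda$ or the scale. In Lemma \ref{circ}(1), Lemma \ref{bdd} and Proposition \ref{sign} they do not depend on $w$ either.

\subsection{Random walk estimates}

Let $W$ be a simple random walk from a site $o$, independent of the field. Let $G_A$ be the Green's function of the Laplacian in $\Z^2\setminus A$. We use the standard estimates of \cite{LL}. In particular, by Beurling's estimate, if the components of $A$ have diameter at least $cR$, then a walk from $y$ leaves $B(y,R)$ before hitting $A$ with probability at most $C(d(y,A)/R)^{1/2}$. It follows that
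\begin{equation}\label{green}
G_A(z,y)\le C\Big(\frac{d(z,A)\wedge d(y,A)}{|z-y|\wedge R}\Big)^{1/2}\quad\text{if }|z-y|\ge\tfrac12d(y,A).
\end{equation}
If $A$ is connected and infinite, the harmonic measure from $y$ of a site $z\in A$ is at most $C(1+|z-y|)^{-1/2}$.

For $R$ a power of two, let $\mathcal G_R=\frac R{64}\Z^2$. For $A$ connected and infinite, and fixed $L$,
\begin{equation}\label{count}
\E\big[\#\{x\in\mathcal G_R: d(x,A)\le LR,\ W\text{ visits }B(x,LR)\text{ by the time it hits }A\}^2\big]\le C(L).
\end{equation}
Indeed, after each such visit the walk has probability at least $c$ to hit $A$ before moving by $10LR$.

\subsection{The discrete GFF and its local sets}

For $A\supset\Lambda^c$, let $h_A$ be the harmonic extension of $\psi|_A$. A random set $A$ is \emph{local} if, given some auxiliary randomness independent of $\psi$, each event $\{A=A_0\}$ is determined by $\psi|_{A_0}$. Let $\mathcal F_A$ be generated by $A$, $\psi|_A$ and the auxiliary randomness. Given $\mathcal F_A$, the field $\psi-h_A$ is a zero boundary GFF off $A$. The set $\hat K$ is local, and we write $h=h_{\hat K}$.

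If $A\subset A'$ are local and $y$ is $\mathcal F_A$-measurable, then
\begin{equation}\label{nested}
\P\Big(|h_{A'}(y)-h_A(y)|>\eta,\ \max_{z\in A'}G_A(z,y)\le v\Big)\le2e^{-\eta^2/(2v)} .
\end{equation}
To see this, note that $G_A(y,y)-G_{A'}(y,y)\le\max_{A'}G_A(\cdot,y)$. Then apply the tower property and Markov's inequality to $\E[e^{\theta\psi_y}\mid\mathcal F_A]=\exp(\theta h_A(y)+\theta^2G_A(y,y)/2)$.

We call the law of the zero boundary GFF in a disc the \emph{reference law} of that disc. Under it, $\psi$ stands for this field. Two families of laws indexed by the scale are \emph{comparable} if events of small probability under either have small probability under the other, uniformly in the scale.

\begin{lemma}\label{comp}
Fix bounded open sets $U''\Subset U'\Subset U$. The restrictions to $RU''$ of the following fields are comparable:
\begin{enumerate}
\item the zero boundary GFF in $RU$;
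\item the same field plus a harmonic function that is bounded on $RU'$ by a given constant;
\item the stationary field with covariance $(-\Delta+R^{-2})^{-1}$.
\end{enumerate}
The first two remain comparable, uniformly in $\Lambda$, if $RU$ is replaced by $RU\cap\Lambda$ and the harmonic function vanishes off $\Lambda$.
\end{lemma}

\begin{proof}
After multiplication by a cutoff, the harmonic function has bounded energy by Caccioppoli's inequality. The Cameron--Martin formula then compares (1) and (2). In the same way, (3) is comparable to the massive field with zero boundary values in $RU$. The density of the latter with respect to (1) is proportional to $e^{-Q/2}$, where $Q=R^{-2}\sum_x(\phi_x^2-\E\phi_x^2)$. This is a centred positive quadratic form of bounded variance, so $\E e^{-\theta Q}\le e^{C\theta^2}$ for $\theta>0$. Hence the density is bounded in $L^2$ and its logarithm is tight.
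\end{proof}

For a disc $B$ and a function $f$ that is constant off $\Lambda$, let $H_Bf$ be harmonic in $B\cap\Lambda$ and equal to $f$ elsewhere. Let $\bar f_B$ be the average of $f$ over $B$, and put
\[
Y_B(f)=\max_{\frac34B}|H_Bf-\bar f_B| .
\]
The Poincar\'e and mean value inequalities give $Y_B(f)\le C\|\nabla f\|_{\ell^2(B)}$ and $\E Y_B(\phi)\le C$. If $\frac78B$ meets $\Lambda^c$, one uses here that $\Lambda^c$ is connected and that $|H_B\phi|$ is subharmonic in $B$. For $n$ discs with bounded overlap, $\sum_iY_{B_i}$ is therefore $C\sqrt n$-Lipschitz in the Cameron--Martin norm. Gaussian concentration gives
\begin{equation}\label{ld}
\P\Big(\sum_{i\le n}Y_{B_i}(\phi)\ge Mn\Big)\le e^{-cM^2n}\qquad(M\ge C).
\end{equation}

\subsection{Monotonicity of the absolute value}

Given $\psi$, let each edge $xy$ with $\psi_x\psi_y>0$ belong to $\omega$ independently with probability $1-e^{-2\psi_x\psi_y}$. The clusters of $\omega$ are the traces of the sign clusters of the metric graph GFF \cite{Lup,LW}. Put $\xi=(|\psi|,\omega)$. Given $\xi$, the clusters carry independent fair signs, except that those attached to $\Lambda^c$ are positive.

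For $U\subset\Lambda$, let $\xi_U$ consist of $|\psi|$ on $U$ and of $\omega$ on the edges meeting $U$. We call the remaining data ``$\xi$ off $U$''. The next lemma is a form of the absolute-value FKG property, see \cite{LO}.

\begin{lemma}\label{fkg}
Given $\xi$ off $U$, the law of $\xi_U$ depends only on $|\psi|$ on $\hat U\setminus U$ and on the way these sites are connected off $U$. This law is positively associated. Under it, $|\psi|$ stochastically dominates the absolute value of the zero boundary GFF in $U$.
\end{lemma}

\begin{proof}
Write $m=|\psi|$. The density of $\xi$ is proportional to
\[
e^{-2\sum_xm_x^2}\ 2^{k(\omega)}\prod_{xy\in\omega}(e^{m_xm_y}-e^{-m_xm_y})\prod_{xy\notin\omega}e^{-m_xm_y},
\]
where $k(\omega)$ counts clusters with $\Lambda^c$ wired. This gives the first assertion.

The conditional density of $m|_U$ is proportional to $e^{-2\sum m_x^2}Z(m)$. Here $Z$ is the Ising partition function with couplings $m_xm_y$ on the edges meeting $U$, and with connected boundary sites identified. By Griffiths' inequalities, $\partial_{m_x}\log Z=\sum_{y\sim x}m_y\langle\sigma_x\sigma_y\rangle$ increases with all the other values of $m$, including the boundary ones. This is the FKG lattice condition, and it also gives the domination. Finally, given $m$, the configuration $\omega$ is an FK-Ising model, which is positively associated and increasing in $m$.
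\end{proof}

Let $E$ be an increasing, resp.\ decreasing, event of $\xi_U$, and let $p_E$ be its conditional probability given $\xi$ off $U$. By association and Strassen's theorem, we can replace $\xi_U$ by a larger, resp.\ smaller, configuration whose law given $\xi$ off $U$ is the original one conditioned on $E$. We call this \emph{forcing $E$ in $U$}. We need two properties.
\begin{enumerate}
\item[(F1)] On the event $\{p_E\ge c\}$, the law of the output is at most $c^{-1}$ times the law of $\xi$.
\item[(F2)] Suppose that $U$ has a fixed shape at scale $R$, that $E$ only involves sites at distance at least $cR$ from $U^c$, and that $E$ has probability at least $c$ under the reference law of a disc of radius $CR$ containing $U$. If the harmonic extension of $\psi$ into $U$ is tight on compact parts of $U$, then $1/p_E$ is tight.
\end{enumerate}
The first is immediate. For the second, Lemma \ref{comp} shows that the conditional probability of $E$ given $(\psi,\omega)$ off $U$ is at least some $c'$, outside an event of small probability $\eta$. Averaging over the signs, $p_E\ge c'/2$ outside an event of probability $2\eta$. This argument is unchanged if the law is weighted by a function of $W$ and of $\xi$ off $U$.

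\subsection{Crossing estimates}

We use the following three results.

\begin{thm}[Theorem 1.1 of \cite{FX}]\label{FX}
Let $\phi$ be the zero boundary GFF in $[-2N,2N]^2$. The probability that $\{|\phi|\le a\}$ contains a left--right crossing of $[-N,N]^2$ tends to $1$ as $a\to\infty$, uniformly in $N$.
\end{thm}

\begin{thm}[Theorem 1 of \cite{KST}]\label{KST}
For each aspect ratio there is an increasing homeomorphism $f$ of $[0,1]$ with the following property. For every positively associated bond percolation that is invariant under the symmetries of $\Z^2$, a rectangle with this aspect ratio is crossed in the long direction with probability at least $f(p)$, where $p$ is the probability of crossing it in the short direction.
\end{thm}

\begin{thm}[Theorems 1--3 of \cite{ALS3}]\label{exc}
The sign clusters of the zero boundary metric graph GFF in a disc, ordered by diameter, converge jointly in law in the Hausdorff distance. The limits are the closures of the clusters of a critical Brownian loop soup. They are pairwise disjoint, and finitely many of them exceed any given diameter.
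\end{thm}

\begin{lemma}\label{circ}\
\begin{enumerate}
\item For all $M,p>0$ there is $a_*$ such that the following holds for every $\Lambda$ and every disc $B$. Given $\phi$ off $B$, if $|H_B\phi|\le M$ on $\frac34B$, then with probability at least $1-p$ there is a circuit around the annulus $\frac12B\setminus\frac14B$ on which $|\phi|\le a_*$.
\item Let $w$ be larger than an absolute constant. Under the reference law of a disc, any fixed finite family of annuli, compactly contained in the disc and scaled with it, has open circuits with probability at least $c$. For an annulus $U\subset\Lambda$ of fixed shape, given $\xi$ off $U$, there is a closed circuit in $U$ with probability at least $c$.
\item For such $w$ there is $\alpha\in(0,1)$ such that, given $\xi$ off $B(x,R)\subset\Lambda$, an open path joins $B(x,r)$ to $B(x,R)^c$ with probability at most $C(r/R)^\alpha$.
\end{enumerate}
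\end{lemma}

\begin{proof}
The absolute value of the stationary massive field is positively associated, by the proof of Lemma \ref{fkg}. Transfer Theorem \ref{FX} to this field by Lemma \ref{comp}. Apply Theorem \ref{KST} to the edges with both ends in the level set, glue finitely many rectangles, and transfer back. This proves (1) for the reference law of $B$. By Lemma \ref{fkg} the absolute value is smaller for the zero boundary field in $B\cap\Lambda$, and Lemma \ref{comp} allows us to add $H_B\phi$.

The first part of (2) follows from (1), Lemma \ref{comp} and association, by chaining small circuits. A Cameron--Martin shift equal to $3w$ on a thinner annulus turns an open circuit into a closed one. The second part therefore holds for the zero boundary field in $U$, and then in general by Lemma \ref{fkg}. Applying it in successive annuli gives (3).
\end{proof}

We always assume that $a_0$ is large enough for (2) and (3) to apply.

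\begin{lemma}\label{disj}
Consider the reference law of $B(0,R)$ and fix $\varrho<1/10$. Let $\mathcal D$ be the event that, for some $x\in B(0,R/2)$, two distinct clusters of the restriction of $\omega$ to $B(x,\varrho R)$ join $B(x,\eta R)$ to the boundary of $B(x,\varrho R)$. Then $\lim_{\eta\to0}\limsup_{R\to\infty}\P(\mathcal D)=0$.

Consequently, if $V^-\subset V\subset B(0,R/2)$ and $d(V^-,V^c)\ge3\varrho R$, the number of clusters of the restriction of $\omega$ to $V\setminus V^-$ that cross from $V^-$ to $V^c$ is bounded by a tight random variable, which does not depend on $V^-$ and $V$.
\end{lemma}

\begin{proof}
A given point $x_0$ almost surely lies in none of the limiting clusters of Theorem \ref{exc}. Hence, for some $\varrho'>0$, the event $E$ that $\omega$ does not cross the annulus of radii $2\varrho'R$ and $\varrho R/4$ around $Rx_0$ has probability at least $1/2$ for large $R$. By compactness it suffices to consider $x\in B(Rx_0,\varrho'R/4)$.

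Force the decreasing event $E$ in the annulus of radii $\varrho'R$ and $\varrho R/2$. On $\mathcal D$, the output has two distinct clusters of diameter at least $\varrho'R/2$ within distance $2\eta R$ of each other. By Theorem \ref{exc}, (F1) and (F2), this has small probability.

For the last assertion, each crossing cluster contains a site at distance at least $\varrho R$ from $V^-\cup V^c$. If there are many such clusters, two of these sites are close, and $\mathcal D$ occurs.
\end{proof}

\section{The harmonic function of the cluster}\label{s.harm}

\subsection{The boundary values are bounded}

The following lemma adapts the maximum principle argument of \cite[Section 3]{SS1}.

\begin{lemma}\label{bdd}
Let $\mu$ be a positive measure on $\hat K$ determined by $K$, with total mass $|\mu|$ and largest atom $\mu_*$. Then
\[
\P\Big(\sum_x\mu(x)|\psi_x|\ge(w+C)|\mu|+\eta\ \Big|\ K\Big)\le e^{-\eta/\mu_*}.
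\]
\end{lemma}

\begin{proof}
Condition on $K$ and tilt the law by $\exp(\theta\sum\mu(x)|\psi_x|)$, with $0\le\theta\le1/\mu_*$. Let $m$ be the largest tilted mean of $(|\psi_x|-w)^+$ over $x\in\hat K$.

If $y\notin\hat K$ is adjacent to $\hat K$, then $\psi_y$ is a convex combination of values on $\hat K$ plus a centred Gaussian of variance at most $1$. So the mean of $(|\psi_y|-w)^+$ is at most $m+1$.

Let $x\in\hat K\setminus K$, and let $v$ be the average of $\psi$ over its neighbours. Given the other sites, $\psi_x$ has density proportional to $e^{-2(s-v)^2+\theta\mu(x)|s|}1_{|s|>w}$. The conditional mean of $|\psi_x|-w$ is thus at most $(|v|-w)^++C$. One of the four neighbours of $x$ is open, so $m\le\frac34(m+1)+C$ by convexity. Hence $m\le C$.

The logarithm of the Laplace transform of $\sum\mu(x)|\psi_x|$ therefore has derivative at most $(w+C)|\mu|$ on $[0,1/\mu_*]$. We conclude by Markov's inequality.
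\end{proof}

Taking point masses, we see that $h(W_n)$, stopped on hitting $\hat K$, is a martingale bounded in $L^2$, uniformly in $\Lambda$ and $o$.

\subsection{Each hole has a sign}

The function $h-u$ is the harmonic extension of $\phi$ from $\hat K$. We show that it stays away from zero at macroscopic distance from $K$. This fixes the value of $a_0$.

\begin{prop}\label{sign}
There is $a_0$ such that for $a,b\ge a_0$ and every $\delta>0$,
\[
\P\big(\exists z:\ d(z,K)\ge\delta\diam\Lambda,\ |h(z)-u|\le2\lambda\big)\longrightarrow0\qquad\text{as }\diam\Lambda\to\infty .
\]
\end{prop}

\begin{proof}
Fix $n$, and suppose that such a site $z$ exists. Interpolate $h$ bilinearly. The component of $\{h=h(z)\}$ containing $z$ comes within bounded distance of $K$. Otherwise it could be surrounded, away from $\hat K$, by a Jordan curve on which $h-h(z)$ has a strict sign, contradicting the maximum principle.

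Call \emph{Whitney squares} the maximal dyadic squares $Q$ with $d(Q,K)\ge100\diam Q$. If $\Lambda$ is large, we obtain distinct Whitney squares $Q_1\ni z,Q_2,\dots,Q_n$ such that consecutive ones touch, and each contains a point $z_i$ with $h(z_i)=h(z)$. Let $B_i'$ be the disc concentric with $Q_i$ of radius $2\diam Q_i$. These discs avoid $\hat K$ and have bounded overlap.

\textsc{Disjoint discs without circuits.}
Let $p$ be a site of $K$ nearest to $z_i$. Follow the circle with centre $p$ from $z_i$ until it comes within distance $1$ of $K$, at a point $p'$. Take the two discs of radius $\diam Q_i$ around $p$ and $p'$, with centres rounded to a grid $64$ times finer than $Q_i$. If $B$ is either of them, there is no open circuit in $\frac12B\setminus\frac14B$. Indeed, such a circuit would belong to $K$, and it would cut the segment $[z_i,p]$ or the arc from $z_i$ to $p'$.

Go through the squares in order of increasing size. For each, select one of its two discs, and call it $B_i$, provided it is disjoint from the discs already selected. We claim that the number $k$ of selected discs is at least $cn$.

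If a square of side $2^j$ is skipped, there are two selected centres within distance $C2^j$ of it whose mutual distance is at least $c2^j$. Let $\mathcal N_0$ be the set of selected centres, and let $\mathcal N_{j+1}$ be a maximal $2^{j+1}$-separated subset of $\mathcal N_j$. Near the skipped square there is then a point of $\mathcal N_{j-C}\setminus\mathcal N_{j+C}$. Each centre plays this role for a bounded number of squares, so $n-k\le Ck$.

The squares and the selected discs can be chosen in at most $C(\delta)C^n$ ways.

\textsc{The field is moderate in many of these discs.}
Put $\phi^K=\psi-h$. On $B_i'$ we have $h-u=H_{B_i'}\phi-H_{B_i'}\phi^K$. Hence $|H_{B_i}\phi|\le2\lambda+T_i$ on $\frac34B_i$, where
\[
T_i=Y_{B_i}(\phi)+|\bar\phi_{B_i}-\bar\phi_{B_i'}|+Y_{B_i'}(\phi)+Y_{B_i'}(\phi^K)+|\bar\phi^K_{B_i'}| .
\]
For a fixed choice of squares and discs, the sum over $i$ of each of these five terms satisfies the bound \eqref{ld}. For the last two terms this is meant conditionally on $K$. All the terms have bounded mean, so only the Lipschitz constants of the second and the fifth need comment.

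The second is $|\sum_eg_i(e)\nabla\phi(e)|$ for a flow with $|g_i|\le C/\diam Q_i$, supported within distance $C\diam Q_i$ of $Q_i$. For each $i$, the sum of $\langle|g_i|,|g_j|\rangle$ over the squares $Q_j$ that are not smaller than $Q_i$ is bounded by a geometric series. Hence $\|\sum_i|g_i|\|_2^2\le Cn$.

For the fifth we use Hardy's inequality $\sum_xf(x)^2/d(x,K)^2\le C\|\nabla f\|_2^2$ for $f$ vanishing on $K$. It holds because $K$ is connected and infinite: apply \cite{Anc} to the interpolation of $f$.

Choose $M$ large. Outside an event of probability $C(\delta)2^{-n}$, at least $cn$ of the disjoint discs $B_i$ then satisfy $|H_{B_i}\phi|\le M$ on $\frac34B_i$ and have no open circuit. Given the field off a fixed family of disjoint discs, the fields inside them are independent. By Lemma \ref{circ}(1), this has probability at most $C(\delta)C^np^{cn}$, where $p$ is as small as we wish if $a_0$ is large. The upper limit in the statement is thus at most $C(\delta)2^{-n}$ for every $n$.
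\end{proof}

\subsection{The field seen from the harmonic measure}

The place where $W$ meets $K$ depends on the field. We now show that the field is nevertheless typical there, at every scale.

Let $K_{x,R}$ be the cluster obtained when the sites of $B(x,R)$ are declared closed. Let $N(x,R)$ be the event that $K_{x,R}$ meets $B(x,3R)$ and that $W$ visits $B(x,3R)$ by the time it hits $\hat K_{x,R}$. This event is determined by $W$ and by $|\psi|$ off $B(x,R)$, and it increases with $R$. It holds whenever the same two conditions hold for $K$ itself. We write $\sum'_x$ for the sum over the $x\in\mathcal G_R$ with $B(x,200R)\subset\Lambda$.

\begin{lemma}\label{weight}
Uniformly in $R$, $\Lambda$ and $o$,
\[
{\sum_x}'\P(N(x,R))\le C,\qquad\lim_{M\to\infty}{\sum_x}'\P\Big(N(x,R),\ \max_{B(x,3R/4)}|H_{B(x,R)}\psi|>M\Big)=0 .
\]
Consequently, if the events $\mathcal B_x$ are determined by $(\psi,\omega)$ in $B(x,R/2)$ and have uniformly small probability under the reference law of $B(x,R)$, then $\sum'_x\P(N(x,R)\cap\mathcal B_x)$ is small.
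\end{lemma}

\begin{proof}
Condition on $W$ and on $\xi$ off $B(x,6R)$. This decides whether $K$ meets $B(x,7R)$. The condition on the walk in $N(x,R)$ is increasing in $|\psi|$. So is the existence of a closed circuit in $B(x,5R)\setminus B(x,4R)$, which has conditional probability at least $c$ and implies $K=K_{x,R}$. By association,
\[
c\,\P(N(x,R))\le\P\big(K\text{ meets }B(x,7R),\ W\text{ visits }B(x,3R)\text{ by the time it hits }\hat K\big),
\]
and \eqref{count} gives the first bound. Likewise, the sum of $\P(N(x,2^kR))$ over the $x\in\mathcal G_R$ with $B(x,10\cdot2^kR)\subset\Lambda$ is at most $C4^k$.

Put $H_k=H_{B(x,2^kR)}\psi$, and let $k_*\ge4$ be the last $k$ with $B(x,10\cdot2^kR)\subset\Lambda$. Write
\[
H_4=\sum_{4\le k<k_*}(H_k-H_{k+1})+H_{k_*} .
\]
The oscillation on $B(x,12R)$ of the term of index $k$ is at most $C2^{-k}$ times a variable with uniform Gaussian tails. For $k<k_*$ this variable is independent of $N(x,2^{k+1}R)$. For $k=k_*$ it is independent of the event that $W$ visits $B(x,3\cdot2^kR)$ by the time it leaves $\Lambda$, to which \eqref{count} applies with $A=\Lambda^c$. Therefore
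\[
{\sum_x}'\P\Big(N(x,R),\ \operatorname*{osc}_{B(x,12R)}H_4>M\Big)\le C\sum_k4^ke^{-cM^22^k}.
\]

On $N(x,R)$ an open path crosses $B(x,8R)\setminus B(x,4R)$. Suppose that $|H_4|>w+a_*$ throughout this annulus. Then there is no circuit in it on which $|\psi-H_4|\le a_*$. By Lemma \ref{circ}(1), this has small conditional probability given $W$ and the field off $B(x,16R)$ when $a_*$ is large. So $H_4$ is tight on $B(x,12R)$ in the required sense.

Finally, $H_0-H_4$ is tight on $B(x,3R/4)$ and independent of $N(x,16R)$. This gives the second bound. The consequence follows from Lemma \ref{comp}.
\end{proof}

\subsection{The harmonic function is flat at most scales}

Fix $\zeta>0$. Call a site $v$ \emph{rough at scale $r$} if $d(v,K)\le2r$ and there is a path from $v$ in $B(v,5r)$, at distance at least $\zeta r$ from $K$, along which $h$ oscillates by more than $\zeta$.

\begin{lemma}\label{rough}
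The sum, over the powers of two $r\ge C(\zeta)$, of the probability that $W$ visits a site that is rough at scale $r$ before hitting $\hat K$ is at most $C(\zeta)$.
\end{lemma}

\begin{proof}
Let $M^r$ be the martingale that sums the increments of $h(W_n)$ made before hitting $\hat K$ and while $\zeta r/2\le d(W_n,K)\le10r$. Each increment is used for at most $C(\zeta)$ scales, so $\sum_r\E[(M^r_\infty)^2]\le C(\zeta)$.

From a rough site, the walk has probability at least $c(\zeta)$ to stay within $\zeta r/4$ of the path until it has surrounded both the site where $h$ is largest and the site where $h$ is smallest. By the maximum principle, $M^r$ then oscillates by more than $\zeta$. We conclude by Doob's inequality.
\end{proof}

\section{Pivotal discs}\label{s.piv}

We will attach a path to the cluster by opening sites in a small disc. In this section we show that, for most such discs, this has no visible effect elsewhere.

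Let $\be$ be a large integer and $q\in\beta\Z^2$. Let $\mathcal O_q$ be the event that there is an open circuit in $B(q,5\beta)\setminus B(q,4\beta)$. Given $c_1>0$, call $q$ \emph{flexible} if the values of $\xi$ in the annulus $B(q,9\beta)\setminus B(q,6\beta)$ ensure that
\[
\P(\mathcal O_q\mid\xi\text{ off }B(q,6\beta))\ge c_1,
\]
whatever $\xi$ is further out.

\begin{lemma}\label{flex}
For every $\theta>0$ there is $c_1$ such that the following holds under the reference law of $B(x,R)$, with probability at least $1-C(R/\beta)^22^{-n}$. Along any $*$-path of $n$ distinct points of $\beta\Z^2$ in $B(x,R/4)$, at most $\theta n$ points $q$ are not flexible and have an open path from $B(q,3\beta)$ to $B(q,10\beta)^c$. Here $\beta$ and $R/\beta$ are large.
\end{lemma}

\begin{proof}
Let $B=B(q,20\beta)$. Under the reference law of $B$, the conditional probability above is bounded below in probability, by (F2). The number $k$ of $\omega$-clusters crossing the annulus is tight by Lemma \ref{disj}. Changing $\xi$ further out only changes the way these clusters are wired together, and so changes conditional probabilities by a factor at most $4^k$. Hence $q$ is flexible with probability tending to $1$ as $c_1\to0$. By Lemma \ref{comp} the same is true given $\psi$ off $B$, as long as $H_B\psi$ is bounded on $\frac34B$.

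If instead $|H_B\psi|$ is large throughout $\frac34B$, the open path is unlikely by Lemma \ref{circ}(1). So, for any $M$ and $p$, we can choose $c_1$ such that $q$ is counted with conditional probability at most $p$ whenever $Y_B(\psi)\le M$.

Among $\theta n$ points one finds $c\theta n$ with disjoint discs $B$. There are at most $C(R/\beta)^2C^n$ choices for the path and these points. Choose $M$ by \eqref{ld}, and then $p$.
\end{proof}

Now let $B(x,R)\subset\Lambda$, let $S\subset B(x,R)$ be a disc, and let $P$ be any deterministic set. Let $F$ be the indicator that $\Lambda^c\cup S$ is joined to $P$ by an open path, the sites of $S$ being declared open. Let $F^q$ be the same indicator when the sites of $B(q,3\beta)$ are declared open as well. Call $q$ \emph{pivotal} if $F^q>F$.

\begin{prop}\label{piv}
Given $\xi$ off $B(x,R)$, the expected number of flexible pivotal points $q\in\beta\Z^2$ with $B(q,20\beta)\subset B(x,R)\setminus(S\cup P)$ is at most $Cc_1^{-1}(R/\beta)^{1-\alpha/2}$.
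\end{prop}

\begin{proof}
It is enough to consider the centres $q$ of one partition of the plane into squares of side $20\beta$. Explore the cluster of $\Lambda^c\cup S$ by revealing $\xi$ in one square at a time. Each time, choose a square that contains an unrevealed site outside $S$ adjacent to the part of the cluster found so far. By Lemma \ref{circ}(3), a square at distance $j\beta$ from $S\cup B(x,R)^c$ is revealed with probability at most $Cj^{-\alpha}$. The expected number of revealed squares is thus at most $C(R/\beta)^{2-\alpha}$. The square of a pivotal point is always revealed.

Within the square of a point $q$ as in the statement, reveal $\xi_{B(q,6\beta)}$ last, and let $\mathcal H_q$ be the information just before doing so. If $q$ is flexible, then $p_q=\P(\mathcal O_q\mid\mathcal H_q)\ge c_1$. On $\mathcal O_q$ we have $F^q=F$, and both $F^q$ and $1_{\mathcal O_q}$ are decreasing in $\xi$. By Lemma \ref{fkg},
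\[
\E[F(1_{\mathcal O_q}-p_q)\mid\mathcal H_q]=\E[F^q1_{\mathcal O_q}\mid\mathcal H_q]-p_q\E[F\mid\mathcal H_q]\ge c_1\E[F^q-F\mid\mathcal H_q].
\]
Sum over the revealed flexible points. The terms $1_{\mathcal O_q}-p_q$ are bounded martingale differences. By the Cauchy--Schwarz inequality, the expected sum of the left-hand sides is at most the square root of the expected number of revealed squares.
\end{proof}

\section{The height gap}\label{s.gap}

Let $\tau_r$ be the first time that $d(W,K)\le r$, and put
\[
E_r=\{\tau_r>0,\ d(W_{\tau_r},\Lambda^c)\ge2^{20}r\}.
\]
The goal of this section is the following statement. The dependence of $s_r$ on $r$ will be removed in Section \ref{s.lim}.

\begin{thm}\label{gap}
For every $w\ge a_0$ and $\eta>0$ there are an integer $J$ and numbers $s_r$ such that, for every $\Lambda$, $u\in[0,w]$ and $o$, all but at most $J$ powers of two $r$ satisfy
\[
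\P\big(E_r,\ \big||h(W_{\tau_r})|-s_r\big|>\eta\big)\le\eta .
\]
\end{thm}

\subsection{The island}

We use auxiliary scales
\[
r\gg t'\gg t\gg t''\gg\beta .
\]
Their ratios to $r$ are powers of two, which are chosen in this order and do not depend on $r$.

On $E_r$, let $z=W_{\tau_r}$ and let $p$ be a site of $K$ nearest to $z$. Let $y_0$ be a point of $\frac r{256}\Z^2$ nearest to the midpoint of $[z,p]$. Then $B_0=B(y_0,r/4)$ is at distance at least $r/5$ from both $K$ and $W[0,\tau_r]$.

Put $\ell=r/64$ and $S=B(y_0,\ell)$. The \emph{island} $I$ is the union of $S$ and of the sites joined to it by open paths inside $B(y_0,8\ell)$. Let
\[
\mathcal S=\{I\subset B(y_0,4\ell),\text{ and }I\text{ contains an open circuit surrounding }B(y_0,2\ell)\}.
\]
By Lemma \ref{circ}(2), $\mathcal S$ has probability at least $c$ under the reference law of $B_0$. On $\mathcal S$, let $y_2$ be the site at distance $t$ to the right of the lowest rightmost site of $I$, and put
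\[
Z=|h_{\hat I\cup B(y_0,8\ell)^c}(y_2)| .
\]
Both $\mathcal S$ and $Z$ are functions of $\psi(y_0+\cdot)$ on $B(0,r/7)$.

\begin{prop}\label{graft}
For all $\eta,\eta'>0$ one can choose $t/r$ and $J$ such that, for every $\Lambda$, $u$ and $o$, all but $J$ scales $r$ satisfy
\[
\P\big(E_r\cap\mathcal S,\ \big||h(z)|-Z\big|>\eta\big)\le\eta'.
\]
\end{prop}

Let us first explain why this suffices. Put $R=2^{10}r$ and let $x$ be a point of $\mathcal G_R$ nearest to $z$. On $E_r$ the event $N(x,R)$ holds, so Lemma \ref{weight} applies to the field in $B(x,R/2)$. Given $x$, there are boundedly many choices of $y_0$.

\begin{proof}[Proof of Theorem \ref{gap}]
By Lemma \ref{weight} there is $M$ such that, on $E_r$, we have $|H_{B_0}\psi|\le M$ on $\frac34B_0$ outside an event of probability $\eta/2$. Let $s_r$ be a median of $Z$ under the reference law of $B_0$ conditioned on $\mathcal S$.

Condition on $W$, on $y_0$ and on the field off $B_0$. This determines $h(z)$. When the bound on $H_{B_0}\psi$ holds, Lemma \ref{comp} shows that $\mathcal S\cap\{Z\ge s_r\}$ and $\mathcal S\cap\{Z\le s_r\}$ both have conditional probability at least $c(M)$. This constant does not depend on $t$. The probability in the theorem is therefore at most $\eta/2+\eta'/c(M)$, and we take $\eta'=c(M)\eta/2$.
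\end{proof}

The rest of the section is the proof of Proposition \ref{graft}. We call an event \emph{likely} if the probability that it fails while $E_r\cap\mathcal S$ occurs can be made arbitrarily small, uniformly in $\Lambda$, $u$ and $o$, by choosing the auxiliary scales and then discarding boundedly many values of $r$. We write $X\approx X'$ if $|X-X'|\le\eta/10$ is likely.

\subsection{Attaching the island to the cluster}

We work on $E_r\cap\mathcal S$. Follow the circle with centre $p$ from $z$ until it is at distance $t$ from $K$, and let $y_1$ be the nearest site. Let $p'$ be a leftmost site of $I$. We draw two curves.
\begin{itemize}
\item The curve $\gamma$ goes from $p$ along $[p,z]$ to $\partial B_0$, crosses the annulus $B_0\setminus B(y_0,8\ell)$, and reaches $p'$ horizontally from the left.
\item The curve $\gamma'$ goes from $y_1$ along the circle to $z$, then along $[z,p]$ to $\partial B_0$, crosses the same annulus, and reaches $y_2$ horizontally from the right.
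\end{itemize}
The two crossings of the annulus can be kept at distance $cr$ from each other. Hence there is $\rho=c_0r$, with $c_0$ a small absolute constant, such that
\[
d(\gamma,\gamma'\cup W[0,\tau_r])\ge10\rho,\qquad d(y_i,S)\ge10\rho,\qquad|y_1-y_2|\ge10\rho .
\]
Moreover $d(\gamma',K\cup I)\ge t/2$. In particular, Lemma \ref{rough} gives
\begin{equation}\label{first}
h(z)\approx h(y_1).
\end{equation}
Let $V^-$ and $V$ be the $2\rho$- and $4\rho$-neighbourhoods of $\gamma$. We will change $\xi$ only inside $V^-$.

\medskip
\textsc{The endpoints of the link.}
Call a point of $\beta\Z^2$ \emph{free} if its distance to $K\cup I$ exceeds $2\beta$. Among the free points in $B(p,\rho)$, take the connected component that runs along $\gamma$. Its exterior boundary in $\beta\Z^2$ is $*$-connected and has diameter at least $\rho/2$. It passes within distance $C\beta$ of $p$, since the non-free points next to $K$ lead from there out of the disc. It therefore contains a $*$-path of $n=\lfloor\rho/(10\beta)\rfloor$ distinct points in $B(p,\rho/2)$, none of them free.

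Choose $q_1$ uniformly on this $*$-path, with independent randomness. Choose $q_2$ near $p'$ in the same way. Join $q_1$ to $q_2$ by a path $\Gamma$ of edges of $\beta\Z^2$, within distance $\rho$ of $\gamma$, all of whose other vertices are free. Then $d(\Gamma,K\cup I)>\beta$.

Let $v$ be a point of $\frac r{256}\Z^2$ nearest to $z$, and let $\sigma\le\tau_r$ be the first visit of $W$ to $B(v,r/100)$. Let $P$ be the union of the $\frac r{10}$-neighbourhood of $W[0,\sigma]$ and of the squares of the grid $t''\Z^2$ in $B(x,R)$ that are at distance at least $t''$ from $K\cup I$.

\begin{claim}\label{nonpiv}
It is likely that neither $q_1$ nor $q_2$ is pivotal for $S$ and $P$.
\end{claim}

\begin{proof}
By Lemmas \ref{flex} and \ref{weight} both points are likely to be flexible, for some $c_1$ that does not depend on $\beta$. Given $x$ and $W$, the number of possible pairs $(S,P)$ is bounded in terms of $r/t''$. Apply Proposition \ref{piv} to each pair, conditionally on $W$ and on $\xi$ off $B(x,R)$, and sum over $x$ by Lemma \ref{weight}. The probability that $q_i$ is flexible and pivotal is at most
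\[
C(r/t'')\,c_1^{-1}\,n^{-1}(R/\beta)^{1-\alpha/2},
\]
which tends to $0$ with $\beta/r$.
\end{proof}

\textsc{The modification.}
Write $\Gamma^s$ for the $s$-neighbourhood of $\Gamma$. We modify $\xi$ in two steps.
\begin{enumerate}
\item In $\Gamma^{\beta/2}$, force the increasing event that no open path goes from distance $\beta/8$ to distance $\beta/4$ from $\Gamma$.
\item In $U=\Gamma^{\beta/10}\cup B(q_1,3\beta)\cup B(q_2,3\beta)$, force the following decreasing event. There are open circuits in the two annuli $B(q_i,2.8\beta)\setminus B(q_i,2.2\beta)$, and they are joined by an open path in $\Gamma^{\beta/20}$.
\end{enumerate}
Let $\xi'=(|\psi'|,\omega')$ be the result, and $K'$ its open cluster of $\Lambda^c$.

The first step does not touch $K\cup I$, and the second only opens sites. The two new circuits meet $K$ and $I$ respectively. Hence $K'$ contains $K$, the open circuit of $I$, and all of $I$ outside that circuit.

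Conversely, take a site of $K'$ outside $\Gamma^{4\beta}$, and follow a $\xi'$-open path from it towards $\Lambda^c$ until just before it first enters $U$. This piece was open after the first step, and hence also before it. It cannot approach $\Gamma^{\beta/10}$, because of the first step. So it ends in $\Lambda^c$ or next to one of the discs $B(q_i,3\beta)$. By Claim \ref{nonpiv}, it is likely that
\begin{equation}\label{avoid}
(K'\setminus\Gamma^{4\beta})\cap P=\emptyset .
\end{equation}

\textsc{The signs.}
Give new independent fair signs to the clusters of $\omega'$ that meet $V$, those attached to $\Lambda^c$ being positive. The remaining clusters are also clusters of $\omega$. Those that are not contained in one of the discs $B(y_i,\rho)$ keep their signs.

By Lemmas \ref{disj} and \ref{weight}, it is likely that at most one cluster of the restriction of $\omega$ to $B(y_i,\rho)$ joins $B(y_i,t')$ to the boundary of that disc. This is the requirement on $t'$. Let $\sigma_i=\pm1$ be the ratio of the new and old signs of this cluster, with $\sigma_i=1$ if there is not exactly one. Multiply by $\sigma_i$ the signs of the clusters contained in $B(y_i,\rho)$.

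This defines a field $\psi'$. All the earlier choices were independent of the signs, so given $\xi'$ and $W$ the new signs have the correct law. Moreover, it is likely that
\begin{equation}\label{flip}
\psi'=\sigma_i\psi\quad\text{on }B(y_i,t'),\qquad i=1,2 .
\end{equation}

\textsc{The new field is typical.}
Let $h'$ be the harmonic extension of $\psi'$ from $\hat K'$. For a walk started at $y$, let $X$ be the site where it hits $\hat K'$, and put $h^*(y)=\E_y|\psi'_X|$.

\begin{claim}\label{typical}
We have $h'(y_1)\approx h'(y_2)$. It is also likely that, for $i=1,2$, the average of $h^*$ over $B(y_i,\rho)$ is at most $C$, and that
\begin{equation}\label{tail}
\E_{y_i}\big[|\psi'_X|;\text{ the walk leaves }B(y_i,t')\text{ by the time it hits }\hat K'\big]\le C(t/t')^{1/2}.
\end{equation}
\end{claim}

\begin{proof}
All the ratios of scales are now fixed, so given $x$ there are boundedly many possible paths $\Gamma$. For each of them, both forced events have reference probability at least a constant, as they are implied by chains of closed, resp.\ open, circuits. The modification does not affect $N(x,R)$.

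By Lemma \ref{weight} and (F2), the conditional probability of the first event is likely to exceed some $c_2>0$. Using (F1) for the first step, and then (F2) again, that of the second is likely to exceed some $c_3>0$. Call this likely event $\mathcal L$. By (F1), for any events $\mathcal B_{x'}$ concerning the field and the walk,
\[
\P\big(E_r\cap\mathcal S\cap\mathcal L,\ (\psi',W)\in\mathcal B_x\big)\le C'{\sum_{x'}}'\P\big((\psi,W)\in\mathcal B_{x'}\big),
\]
where $C'$ depends on all the choices made so far, but not on $r$.

On the event \eqref{avoid}, the walk reaches $W_\sigma$ before hitting $\hat K'$. The curve $\gamma'$ and the segment $[W_\sigma,z]$ are at distance at least $t/4$ from $K'$. So if $|h'(y_1)-h'(y_2)|>\eta/10$, then $W_\sigma$ is rough for $\psi'$, for a suitable fixed $\zeta$. Take for $\mathcal B_{x'}$ the event that $W$ visits a rough site in $B(x',R)$ before hitting $\hat K$. By \eqref{count}, the Cauchy--Schwarz inequality and Lemma \ref{rough}, the right-hand side is small for all but boundedly many $r$.

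The two other quantities are integrals of $|\psi'|$ against measures determined by $K'$ and $y_i$. Their masses are at most $1$ and $C(t/t')^{1/2}$, and their atoms are $O(r^{-1/2})$. By Lemma \ref{bdd}, for the unmodified field the conditional probability given the cluster that either bound fails for some possible $y_i\in B(x',R)$ is at most $CR^2e^{-c'\sqrt r}$. We sum over $x'$ by \eqref{count}.
\end{proof}

\subsection{The modification does not change the boundary values}

Near $y_1$ and $y_2$ the set $K'$ is close to $K\cup I$, but need not be equal to it. We may have attached open paths that run along its boundary. It remains to check that these do not matter.

The sets $\hat K\subset A=\hat K\cup\hat I\subset\hat I\cup B(y_0,8\ell)^c$ are local. Here and below, local sets that are only defined on an event are extended by stopping the exploration when the event is seen to fail. By \eqref{green} and \eqref{nested}, with $v=C(t/\rho)^{1/2}$,
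\begin{equation}\label{second}
h(y_1)\approx h_A(y_1),\qquad Z\approx|h_A(y_2)| .
\end{equation}
Put $A'=A\cup V\cup\hat K'$.

\begin{claim}\label{c3}
For $i=1,2$ we have $h_A(y_i)\approx h_{A'}(y_i)$.
\end{claim}

\begin{proof}
The set $A'$ need not be local, because forcing an event uses connections that may run far away. However, it only uses a bounded amount of such information.

Let $k$ be the number of clusters of the restriction of $\omega$ to $V\setminus V^-$ that cross from $V^-$ to $V^c$. By Lemmas \ref{disj} and \ref{weight}, it is likely that $k\le k_0$, for a constant $k_0$ that does not depend on the auxiliary scales. By Lemma \ref{fkg}, the two steps of the modification can be performed using only $\Gamma$, the values of $\xi$ in $V$, independent randomness, and the partition $\pi$ of these $k$ clusters given by the connections off $V^-$.

Performing them with a prescribed partition $\pi$ yields a local set $A_\pi\supset A$. On $\{k\le k_0\}$, the set $A'$ is one of these at most $k_0^{k_0}$ local sets.

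By \eqref{avoid}, every site of $A'$ in $B(y_i,\rho)$ is within distance $Ct''$ of $A$. So \eqref{green} gives
\[
\max_{A'}G_A(\cdot,y_i)\le C(t/\rho)^{1/2}+C(t''/t)^{1/2}.
\]
We apply \eqref{nested} to each $A_\pi$.
\end{proof}

\begin{claim}\label{c4}
For $i=1,2$ we have $h_{A'}(y_i)\approx\sigma_ih'(y_i)$.
\end{claim}

\begin{proof}
Let $O$ be the component of $\Z^2\setminus A'$ containing $y_i$. On $O$ write $h_{A'}=f+g$, where $f$ is the contribution of the walks that hit $A'$ in $V$. Extend $f$ by zero off $O\cup V$.

The sites of $\hat I$ that are not in $\hat K'$ are hidden behind the open circuit of $I$. So the walks contributing to $g$ hit $A'$ at their first visit to $\hat K'$. As $|\psi'|=|\psi|$ off $V$, we get $|g|\le h^*$ on $O$. By \eqref{flip} and \eqref{tail},
\[
|g(y_i)-\sigma_ih'(y_i)|\le C(t/t')^{1/2}.
\]
The function $|f|$ is subharmonic in $B(y_i,\rho)$. Beurling's estimate and the mean value inequality give
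\[
|f(y_i)|\le C(t/\rho)^{1/2}\,\rho^{-2}\sum_{y\in O\cap B(y_i,\rho)}\big(|h_{A'}(y)|+h^*(y)\big).
\]
By Claim \ref{typical}, it remains to show that $\rho^{-2}\sum_y|h_{A'}(y)|$ is tight, uniformly in the auxiliary scales.

Let $m(y)=H_B\psi(y)$, where $B$ is the largest disc around $y$ whose radius is a power of two at most $d(y,A')/2$. For each of the local sets $A_\pi$, the corresponding difference $m(y)-h_{A_\pi}(y)$ is conditionally Gaussian with mean zero and bounded variance. So the average of $|m-h_{A'}|$ has expectation at most $Ck_0^{k_0}$ on $\{k\le k_0\}$.

Next, every site of $A'\cap B(y_i,3\rho)$ lies on or next to a $\psi$-open path of diameter $\rho$. Hence $|m(y)|$ is at most the sum of $|H_{B(y,2^{-j}r)}\psi(y)|$ over those $j\le\log_2r+1$ for which such a path comes within distance $C2^{-j}r$ of $y$. This sum only involves the original field in $B(x,R/2)$. By Lemma \ref{circ}(3), its mean under the reference law is at most $C\sum_j\sqrt{j+1}\,2^{-\alpha j/2}\le C$. Its average over $y\in B(x,R/4)$ is therefore tight, by Lemma \ref{weight}.
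\end{proof}

\begin{proof}[Proof of Proposition \ref{graft}]
By \eqref{first}, \eqref{second} and Claims \ref{typical}, \ref{c3} and \ref{c4},
\begin{align*}
|h(z)|&\approx|h(y_1)|\approx|h_A(y_1)|\approx|h_{A'}(y_1)|\approx|h'(y_1)|\\
&\approx|h'(y_2)|\approx|h_{A'}(y_2)|\approx|h_A(y_2)|\approx Z .\qedhere
\end{align*}
\end{proof}

\section{Identification of the limit}\label{s.lim}

Recall that a local set $A$ of $\Phi$ is \emph{thin} if the conditional mean of the field given the values on $A$ is the harmonic function $h_A$, with no additional mass on $A$. This holds if $h_A$ is bounded and $A$ has Minkowski dimension smaller than $2$ in compact subsets of $D$ \cite[Proposition 4.3]{Sep}. For $a',b'>0$ with $a'+b'\ge2\lambda$, the set $\A_{-a',b'}$ is the only connected thin local set containing $\partial D$ with $h_A\in\{-a',b'\}$; see \cite[Proposition 2]{ASW} and \cite[Section 3.2]{ALS1}.

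\subsection{Subsequential limits}

Along a subsequence, $\phi_\eps$, $K_\eps$ and $h-u$ converge jointly to $\Phi$, a set $A\cup D^c$ with $\partial D\subset A\subset\overline D$, and a distribution. The limiting set is connected, so by Beurling's estimate the Green's functions of the complements converge. It follows, as in \cite{SS2,ALS2}, that $A$ is a local set of $\Phi$ and that $h-u\to h_A$ locally uniformly off $A$.

\begin{lemma}\label{limit}
The set $A$ is thin, $|h_A|\ge2\lambda$ and $|h_A+u|\le w+C$. An independent Brownian motion from a given point of $D$ almost surely hits $A$ before $\partial D$.
\end{lemma}

\begin{proof}
The two bounds follow from Proposition \ref{sign} and Lemma \ref{bdd}. By Lemma \ref{circ}(3), the Minkowski dimension of $A$ in compact sets is at most $2-\alpha$, so $A$ is thin.

Let $z_\delta$ be the first point of the Brownian motion at distance $\delta$ from $\partial D$. It is independent of $(\Phi,A)$. Consider the event that the motion avoids $A\cap D$. On this event, the probability to hit $A\cap D$ starting from $z_\delta$ tends to $0$, by L\'evy's $0$--$1$ law. As $A$ is connected to $\partial D$, this forces $d(z_\delta,A)\ge\delta/2$ for small $\delta$. It follows that the difference of the Green's functions of $D$ and $D\setminus A$ at $(z_\delta,z_\delta)$ tends to $0$. By the continuum version of \eqref{nested}, $h_A(z_\delta)\to0$ in probability on this event. Since $|h_A|\ge2\lambda$, the event is null.
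\end{proof}

\subsection{The constant}

\begin{lemma}\label{const}
In Theorem \ref{gap}, the numbers $s_r$ can be replaced by a single number $s$ that depends only on $w$.
\end{lemma}

\begin{proof}
Take $u=0$, $\Lambda=B(0,N)$ and $o=0$. As $h(W)$ is an $L^2$-bounded martingale, $\E|h(W_{\tau_r})|$ is bounded and non-increasing in $r$. Along a subsequence of values of $N$ it converges for every $r$, to $f(r)$ say. Put $s=\lim_{r\to\infty}f(r)$.

By Lemma \ref{limit} and Beurling's estimate, $\P(E_r)\to1$ as $N\to\infty$ for fixed $r$. Fix a small $\eta$. Each $r$, with at most $J$ exceptions, satisfies the inequality of Theorem \ref{gap} for infinitely many $N$ in the subsequence. For such $r$, the $L^2$ bound gives $|s_r-f(r)|\le C\sqrt\eta$. Hence $|s_r-s|\le C\sqrt\eta$ for all but finitely many $r$. Since the numbers $s_r$ do not depend on $\Lambda$, $u$ or $o$, the lemma follows.
\end{proof}

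\begin{proof}[Proof of Theorem \ref{main}]
Consider a subsequential limit $A$, and an independent Brownian motion $W$ from a given point of $D$. We may assume that the rescaled dyadic radii converge to a sequence $r_j=r_02^{-j}$. Let $\tau_{r_j}$ be the first time that $d(W,A)\le r_j$.

By Lemma \ref{limit}, $W$ hits $A$ inside $D$. So Lemma \ref{const} shows that, for every $\eta>0$ and all but finitely many $j$,
\[
\P\big(\big||h_A(W_{\tau_{r_j}})+u|-s\big|>\eta\big)\le2\eta .
\]
The bounded martingale $h_A(W)$ converges when $W$ hits $A$, and its limit is therefore $-s-u$ or $s-u$.

Since $A$ is thin, $h_A$ has mean zero, and since $|h_A|\ge2\lambda$, these two values have opposite signs. The function $h_A$ does not vanish, so it has a constant sign in each component of $D\setminus A$. In each component it is thus equal to one of the two values.

Put $\kappa=s-w$. The two values are then $-a-\kappa\le-2\lambda$ and $b+\kappa\ge2\lambda$. By uniqueness, $A=\A_{-a-\kappa,b+\kappa}$. As $\kappa$ does not depend on the subsequence, the whole sequence converges.

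Finally, $\kappa\le C$ by Lemma \ref{limit}. Since $\kappa$ depends only on $w$, we may take $b=a_0$ in the inequality $b+\kappa\ge2\lambda$, which gives $\kappa\ge2\lambda-a_0$.
\end{proof}

\end{document}
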